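\documentclass[a4paper,11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\xc}{xc}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\STAB}{STAB}
\DeclareMathOperator{\PMS}{PMS}

\title{Extended Formulations for Bipartite Stable Set Polytopes\\ and Their Radial Cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  The stable set polytope of a bipartite graph with $n$ nodes and $m$ edges is described by $O(n+m)$ inequalities, and it is natural to ask how much can be saved by using auxiliary variables.
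  Aprile, Faenza, Fiorini, Huynh \& Macchia (2017) proved that extended formulations of size $O(n^2/\log n)$ always exist and that size $\Omega(n\log n)$ is sometimes necessary.
  This left open whether any family of bipartite graphs, or even of perfect graphs, requires size $n^{1+\varepsilon}$ for some $\varepsilon>0$.

  We prove that there are bipartite graphs that require size $n^{3/2}/\operatorname{polylog} n$.
  More generally, for all $m\le n^{3/2}/4$, the standard description is optimal in the worst case up to a polylogarithmic factor.
  The lower bound holds already for one radial cone of the polytope.
  Following an idea of Walter \& Weltge, we replace this cone by a face of the antiblocker.
  We then bound the nonnegative rank of a slack matrix of that face by a sum of ordinary ranks.
\end{abstract}

{\small\textbf{Keywords ---} extension complexity; stable set polytope; perfect graphs; radial cones; antiblocker}

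\section{Introduction}

Many polyhedra in combinatorial optimization are projections of polyhedra with far fewer facets.
A \emph{linear extension} of a polyhedron $P$ consists of a polyhedron and a linear map that sends it onto $P$.
Its \emph{size} is the number of facets of that polyhedron, and the least possible size is the \emph{extension complexity} $\xc(P)$.

Exponential lower bounds on this quantity are known for the cut polytope, for stable set polytopes of general graphs~\cite{FMPTW15}, and for the perfect-matching polytope~\cite{Rothvoss17}.
Much less is known about stable set polytopes of perfect graphs.
Yannakakis~\cite{Yannakakis91} constructed extensions of size $n^{O(\log n)}$ for them, where $n$ is the number of nodes, and it is a well-known question whether polynomial size can be achieved, see~\cite{HuL19,Aprile22}.

Even bipartite graphs are poorly understood.
If $G=(V,E)$ is bipartite with $n$ nodes and $m$ edges, then its stable set polytope is
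\begin{equation}
  \label{eqStab}
  \STAB(G)=\{x\in[0,1]^V : x_u+x_v\le 1 \text{ for all } uv\in E\},
\end{equation}
so its extension complexity lies between $n$ and $m+2n$.
Aprile, Faenza, Fiorini, Huynh \& Macchia~\cite{AFFHM17} improved both estimates.
They showed that $\xc(\STAB(G))=O(n^2/\log n)$ holds for all bipartite graphs and, by a rectangle-covering argument, that $\xc(\STAB(G))=\Omega(n\log n)$ holds for incidence graphs of projective planes.
To our knowledge, the latter is still the best lower bound for bipartite graphs, and also for perfect graphs.
In particular, it was not ruled out that all these polytopes have extensions of nearly linear size.
Counting arguments as in~\cite{Rothvoss13} do not help here, since there are only $2^{O(n^2)}$ graphs on $n$ nodes.
A lower bound that exceeds the dimension by a polynomial factor was recently announced for the spanning tree polytope~\cite{NearCubic26}; we make no use of that work.

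Our starting point is a paper of Walter \& Weltge~\cite{WalterW19} on \emph{radial cones}, which arise from a polyhedron by keeping only the inequalities that are tight at a given point.
They showed that a radial cone of a blocking polyhedron has essentially the same extension complexity as a certain face of the blocker, and they used this to obtain lower bounds for the odd-cut polyhedron.
We carry this correspondence over to antiblocking polytopes and apply it to $\STAB(G)$.

\paragraph{Our results.}

\begin{enumerate}[leftmargin=1.5em]
  \item Our main result shows that, for up to $n^{3/2}/4$ edges, auxiliary variables can in general improve on~\eqref{eqStab} by no more than a polylogarithmic factor.
  \begin{theorem}
    \label{thmIntro}
    There is a constant $c>0$ with the following property.
    For all sufficiently large even $n$ and all $1\le m\le n^{3/2}/4$, there is a bipartite graph $G$ with $n$ nodes and $m$ edges such that
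    \[
      \xc(\STAB(G))\ge \frac{c\,m}{(\ln n)^{22}}.
    \]
    In particular, some bipartite graphs satisfy $\xc(\STAB(G))\ge n^{3/2-o(1)}$.
  \end{theorem}
  The inequality holds with high probability for sparse random bipartite graphs.
  It also holds for every bipartite graph of girth at least eight, which gives explicit graphs with $\xc(\STAB(G))=n^{4/3-o(1)}$.

  \item We prove the bound for a single radial cone of $\STAB(G)$, by passing to the edge polytope of $G$, which is a face of the antiblocker.
  As a consequence, we also obtain lower bounds of $n^{3/2-o(1)}$ for order polytopes and for perfectly matchable subgraph polytopes.

  \item Some restriction on the density is necessary.
  We show that a random bipartite graph with edge probability $1/2$ has $\xc(\STAB(G))=O(n\log^4 n)$ with high probability, although it has quadratically many edges.
\end{enumerate}

We do not determine the worst case over all densities, which now lies between $n^{3/2-o(1)}$ and $O(n^2/\log n)$.
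Our argument also does not cover projective planes, and we have not optimized the power of the logarithm.

\paragraph{Outline.}

Section~\ref{secOverview} collects the tools we need and introduces the graphs to which our bound applies.
Section~\ref{secAntiblocking} treats radial cones of antiblocking polytopes and reduces the problem to the nonnegative rank of one matrix.
This rank is bounded in Section~\ref{secMain}.
The upper bound for dense graphs can be found in the appendix.

\section{Overview}
\label{secOverview}

For a polyhedron $P$ and a point $\bar x\in P$, the \emph{radial cone} of $P$ at $\bar x$ is
\[
  K_P(\bar x):=\{\bar x+\lambda(x-\bar x) : x\in P,\ \lambda\ge0\}.
\]
It is described by those inequalities of any linear description of $P$ that are tight at $\bar x$.
The \emph{nonnegative rank} $\rk_+(M)$ of a nonnegative matrix $M$ is the least number of nonnegative rank-one matrices that sum to $M$.
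Given a polytope and finitely many valid inequalities, the associated \emph{slack matrix} lists the slack of each inequality at each vertex.
We will use the following known facts.

\begin{proposition}
  \label{propBasics}
  Let $P$ be a non-empty polyhedron.
  \begin{enumerate}[label=(\roman*)]
    \item\label{itCone} We have $\xc(K_P(\bar x))\le\xc(P)+1$ for all $\bar x\in P$.
    \item\label{itFace} Intersecting $P$ with a hyperplane, and in particular passing to a face, does not increase the extension complexity.
    \item\label{itDim} If $P$ is pointed, then $\xc(P)\ge\dim(P)$.
    \item\label{itSlack} If $P$ is a polytope and $M$ is the slack matrix of some valid inequalities, then $\rk_+(M)\le\xc(P)+1$.
    If these inequalities describe $P$, then $\xc(P)\le\rk_+(M)$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  Part~\ref{itCone} is contained in~\cite[Prop.~2]{WalterW19}.
  For~\ref{itFace}, add the equation to an extension.
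  For~\ref{itDim}, observe that the lineality space of an extension is mapped to the origin and can be factored out.
  What remains is a pointed polyhedron of dimension at least $\dim(P)$, which has at least that many facets.
  Part~\ref{itSlack} is the factorization theorem of Yannakakis~\cite{Yannakakis91}, combined with Farkas' lemma; see also~\cite{FMPTW15}.
\end{proof}

\paragraph{Polyhedra associated to bipartite graphs.}
From now on, $G=(V,E)$ is a bipartite graph with sides $L$ and $R$, with $n$ nodes, $m\ge1$ edges and maximum degree $\Delta$.
An edge $uv$ is always written with $u\in L$ and $v\in R$.
We denote by $N(X)$ the set of all neighbors of nodes in $X$, by $\chi^X$ the characteristic vector of $X$, and by $y(X)$ the sum $\sum_{i\in X}y_i$.
Square brackets around a statement stand for $1$ if it is true and for $0$ otherwise.

The radial cone of $\STAB(G)$ at the vertex $\chi^R$ is
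\[
  K(G)=\{x\in\R^V : x_u\ge0 \text{ for } u\in L,\ \ x_v\le1 \text{ for } v\in R,\ \ x_u+x_v\le1 \text{ for } uv\in E\}.
\]
It is pointed and full-dimensional, so Proposition~\ref{propBasics} gives
\begin{equation}
  \label{eqTrivial}
  n\le\xc(K(G))\le\xc(\STAB(G))+1.
\end{equation}
The \emph{edge polytope} of $G$ is $Q(G):=\conv\{\chi^{\{u,v\}} : uv\in E\}$.
For every $S\subseteq L$, Hall's inequality $y(N(S))\ge y(S)$ is valid for $Q(G)$.
The slack matrix $M$ of these inequalities has a row for each edge $uv$ and a column for each $S\subseteq L$, and its entries are
\begin{equation}
  \label{eqMatrix}
  M_{uv,S}=[v\in N(S)]-[u\in S]=[\,u\notin S \text{ and } v\in N(S)\,].
\end{equation}

\paragraph{Sparse graphs.}
For $w\in L$, let $G_w$ be the subgraph formed by all edges that have an endnode in $N(N(w))$.
For a positive integer $t$, we call $G$ \emph{$t$-sparse} if
\begin{enumerate}[label=(S\arabic*)]
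  \item\label{itCodeg} any two distinct nodes have at most $t$ common neighbors, and
  \item\label{itOrient} for every $w\in L$, each subgraph of $G_w$ with at most $\Delta$ nodes in $L$, or with at most $\Delta$ nodes in $R$, has an orientation in which all out-degrees are at most $t$.
\end{enumerate}
Both conditions are preserved when edges are deleted or $t$ is increased.

\begin{lemma}
  \label{lemSparse}
  \begin{enumerate}[label=(\roman*)]
    \item\label{itGirth} Every bipartite graph of girth at least eight is $1$-sparse.
    \item\label{itRandom} Let $|L|=|R|=n/2$, and let each possible edge be present independently with probability $p\le\sqrt{2/n}$.
    Then the resulting graph is $\lceil\ln n\rceil$-sparse with probability $1-o(1)$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  In~\ref{itGirth}, condition~\ref{itCodeg} holds because there is no cycle of length four.
  Suppose that $G_w$ contains a cycle, and consider a node of this cycle that is farthest from $w$.
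  Its two neighbors on the cycle are both closer to $w$, so it is joined to $w$ by two different paths of length at most three.
  This yields a cycle of length at most six, a contradiction.
  Hence $G_w$ is a forest, and~\ref{itOrient} follows.

  For~\ref{itRandom}, put $t:=\lceil\ln n\rceil$.
  Two given nodes have at least $t$ common neighbors with probability at most $\binom{n/2}{t}p^{2t}\le1/t!$.
  Since $n^2/t!\to0$, condition~\ref{itCodeg} holds with probability $1-o(1)$.
  By Chernoff's bound, the same is true for the event $\Delta\le2\sqrt{n/2}$.

  Now take non-empty sets $X$ and $Y$ on opposite sides with $|X|\le2\sqrt{n/2}$, and let $\sigma:=|X|+|Y|$.
  We have $p|X||Y|\le2\sigma$.
  Therefore, for large $n$, the probability that at least $t\sigma$ edges join $X$ and $Y$ is at most
  \[
    \binom{|X||Y|}{t\sigma}p^{t\sigma}\le\left(\frac{e\,p\,|X||Y|}{t\sigma}\right)^{t\sigma}\le\left(\frac{2e}{t}\right)^{t\sigma}\le n^{-2\sigma}.
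  \]
  There are at most $n^\sigma$ node sets of size $\sigma$, so with probability $1-o(1)$ this happens for no such pair.
  By a theorem of Hakimi~\cite{Hakimi65}, a graph has an orientation with all out-degrees at most $t$ if every node set $W$ spans at most $t|W|$ edges.
  This proves~\ref{itOrient}.
\end{proof}

\section{Antiblocking pairs of polytopes}
\label{secAntiblocking}

A full-dimensional polytope $P\subseteq\R^d_+$ is \emph{antiblocking} if $x\in P$ and $0\le x'\le x$ imply $x'\in P$.
In this case its \emph{antiblocker}
\[
  A(P):=\{y\in\R^d_+ : \scal{x}{y}\le1 \text{ for all } x\in P\}
\]
is an antiblocking polytope with $A(A(P))=P$, see~\cite{Fulkerson72} and~\cite[\S 9.3]{Schrijver86}.
Each point $\bar x\in P$ determines a face of the antiblocker, namely
\[
  F_P(\bar x):=\{y\in A(P) : \scal{\bar x}{y}=1\}.
\]
The next lemma is the antiblocking counterpart of~\cite[Lemma~4]{WalterW19}.
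In contrast to the blocking case, some nonnegativity constraints have to be kept.

\begin{lemma}
  \label{lemPolar}
  Let $P\subseteq\R^d_+$ be an antiblocking polytope and let $\bar x\in P$.
  \begin{enumerate}[label=(\roman*)]
    \item\label{itPolarFace} $F_P(\bar x)=\{y\in\R^d_+ : \scal{\bar x}{y}=1,\ \scal{x}{y}\le1 \text{ for all } x\in K_P(\bar x)\}$.
    \item\label{itPolarCone} $K_P(\bar x)=\{x\in\R^d : x_j\ge0 \text{ whenever } \bar x_j=0,\ \scal{y}{x}\le1 \text{ for all } y\in F_P(\bar x)\}$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  In~\ref{itPolarFace}, the inclusion ``$\supseteq$'' follows from $P\subseteq K_P(\bar x)$.
  Conversely, for $y\in F_P(\bar x)$, $x'\in P$ and $\lambda\ge0$ we have
  \[
    \scal{\bar x+\lambda(x'-\bar x)}{y}=1+\lambda(\scal{x'}{y}-1)\le1.
  \]

  In~\ref{itPolarCone}, all inequalities on the right are valid for $P$ and tight at $\bar x$, which gives ``$\subseteq$''.
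  Since $P=A(A(P))$, the polytope $P$ is described by $x\ge0$ and by $\scal{y}{x}\le1$ for the vertices $y$ of $A(P)$.
  Every inequality of this system that is tight at $\bar x$ appears on the right, which gives ``$\supseteq$''.
\end{proof}

As in~\cite{WalterW19}, such descriptions are turned into linear extensions by a result of Martin.

\begin{proposition}[\cite{Martin91}, see also~{\cite[Prop.~1]{CKWW15}}]
  \label{propMartin}
  For every non-empty polyhedron $Q$, the set $\{x : \scal{y}{x}\le1 \text{ for all } y\in Q\}$ has extension complexity at most $\xc(Q)+1$.
\end{proposition}

Each description in Lemma~\ref{lemPolar} adds at most $d$ inequalities and one equation to a set of this form.
We thus arrive at the following statement.

\begin{theorem}
  \label{thmTransfer}
  Let $P\subseteq\R^d_+$ be an antiblocking polytope and let $\bar x\in P$ with $F_P(\bar x)\neq\emptyset$.
  Then $|\xc(K_P(\bar x))-\xc(F_P(\bar x))|\le d+1$.
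\end{theorem}

Let us apply this to $P=\STAB(G)$ and $\bar x=\chi^R$.
By~\eqref{eqStab}, the antiblocker of $P$ is the convex hull of the characteristic vectors of the empty set, the single nodes and the edges.
Hence $F_P(\chi^R)$ is the convex hull of the characteristic vectors of the nodes in $R$ and of the edges.
Its face defined by $y(L)=1$ is the edge polytope $Q(G)$.
Proposition~\ref{propBasics}, Theorem~\ref{thmTransfer} and~\eqref{eqTrivial} now yield
\begin{equation}
  \label{eqReduction}
  \rk_+(M)\le\xc(Q(G))+1\le\xc(K(G))+n+2\le3\xc(K(G)).
\end{equation}

\section{Radial cones of stable set polytopes}
\label{secMain}

We now prove the lower bound.

\begin{theorem}
  \label{thmMain}
  Let $t\ge\max\{2,\ln n\}$ be an integer and let $G$ be $t$-sparse.
  Then $\xc(K(G))=\Omega(m/t^{22})$.
  If $m\ge16tn$, then also $\rk_+(M)=\Omega(m/t^{22})$.
  The implied constants are absolute.
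\end{theorem}

The idea is as follows.
Fix $v\in R$, and choose for each $w\in N(v)$ a set $S_w\subseteq L$ with $S_w\cap N(v)=\{w\}$.
By~\eqref{eqMatrix}, the rows $uv$ and the columns $S_w$ form a submatrix of $M$ with zeros on the diagonal and ones elsewhere, whose ordinary rank is at least $|N(v)|-1$.
We would like to add up these ranks over all $v$, but one term of a factorization of $M$ may contribute to many of the submatrices.
We therefore choose the sets $S_w$ depending on the factorization.
On a large part of the submatrix of $v$, this makes all terms vanish except those that we call local to $v$, and every term is local to only a few nodes.
Eliminating wide terms by a random choice is a familiar device in proof complexity, see, e.g.,~\cite{BeameP96}.

Throughout this section, $G$ and $t$ are as in Theorem~\ref{thmMain}, and
\[
  a:=200t^4,\qquad \theta:=\frac1{4t}.
\]
A \emph{bundle} is a set $B$ of $a$ nodes, all on the same side, such that at most one node of $G$ has more than $t$ neighbors in $B$.
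If there is such a node, we call it the \emph{center} of $B$.
By~\ref{itCodeg}, any $a$ neighbors of a node $z$ form a bundle with center $z$.
Our first lemma is a sunflower-type statement, which summarizes an arbitrary node set by a few bundles.

\begin{lemma}
  \label{lemBundles}
  Let $X\subseteq L$ or $X\subseteq R$.
  There are a family $\cB(X)$ of at most $a^2$ bundles contained in $X$ and a set $X^\circ\subseteq X$ of at most $2a^3$ nodes with the following property.
  For every $x\in X\setminus X^\circ$, some bundle in $\cB(X)$ has no center or has a center adjacent to $x$.
\end{lemma}

\begin{proof}
  Let $Y$ be an inclusion-wise maximal subset of $X$ in which no node has more than $t$ neighbors.
  If $|Y|\ge a$, then $Y$ contains a bundle without center.
  We let $\cB(X)$ consist of this bundle and put $X^\circ:=\emptyset$.

  Otherwise, let $D$ be the set of nodes with exactly $t$ neighbors in $Y$.
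  By maximality of $Y$, every node of $X\setminus Y$ has a neighbor in $D$.
  Counting common neighbors of pairs in $Y$ and using~\ref{itCodeg}, we get $|D|\binom t2\le t\binom{|Y|}2$, and hence $|D|\le a^2$.
  For every $z\in D$ with at least $a$ neighbors in $X$, we put one bundle consisting of $a$ such neighbors into $\cB(X)$.
  Let $X^\circ$ consist of $Y$ and of the neighbors in $X$ of all other nodes of $D$.
  Then $|X^\circ|\le a+a^3\le2a^3$, and the stated property holds.
\end{proof}

We fix $\cB(X)$ and $X^\circ$ for every $X$.
Let $r:=\rk_+(M)$, so that $r\le m\le n^2$, and write
\begin{equation}
  \label{eqFactorization}
  M_{e,S}=\sum_{k=1}^r\lambda_k(e)\,g_k(S)
\end{equation}
with nonnegative functions $\lambda_k$ and $g_k$.
We refer to the indices $k$ as \emph{terms}.
Let $E_k:=\{e\in E : \lambda_k(e)>0\}$, and let $L_k\subseteq L$ and $R_k\subseteq R$ be the sets of endnodes of the edges in $E_k$.
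We say that $k$ is \emph{active} at $S$ if $g_k(S)>0$.
In this case $M_{e,S}>0$ for all $e\in E_k$, so~\eqref{eqMatrix} shows that
\begin{equation}
  \label{eqActive}
  k \text{ is active at } S\quad\Longrightarrow\quad L_k\cap S=\emptyset \ \text{ and }\ R_k\subseteq N(S).
\end{equation}

Let $W_k\subseteq L$ be the set of centers of the bundles in $\cB(R_k)$.
For $w\in W_k$ we define
\[
  L_{k,w}:=\{u\in L\setminus\{w\} : uv\in E_k \text{ for some } v\in N(w)\}\subseteq L_k.
\]
The term $k$ is \emph{local} to a node $v\in R$ if $v\in R_k^\circ$, or if $v$ is a common neighbor of some $w\in W_k$ and some $u\in L_{k,w}^\circ$.

Next, we collect the bundles that belong to a node $w\in L$.
Let $r_w$ be the number of terms $k$ with $w\in W_k$, and let $\cL(w)$ be the union of the families $\cB(L_{k,w})$ over these terms.
We define three node sets:
\begin{itemize}
  \item $C(w)\subseteq N(N(w))\setminus\{w\}$ is the union of the bundles in $\cL(w)$;
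  \item $J(w)\subseteq R$ is the set of centers of the bundles in $\cL(w)$;
  \item $H(w)$ is the set of nodes in $N(N(w))\setminus\{w\}$ that have more than $2t$ neighbors in $J(w)$.
\end{itemize}
Note that $|C(w)|\le a^3r_w$ and $|J(w)|\le a^2r_w$.
An edge $wv$ is \emph{good} if $a^3r_w\le\Delta$ and $v$ has no neighbor in $C(w)\cup H(w)$.

\begin{lemma}
  \label{lemCounting}
  Every term is local to at most $3a^5t$ nodes, and all but at most $2a^5tr$ edges are good.
\end{lemma}

\begin{proof}
  We have $|W_k|\le a^2$, and each of the sets $R_k^\circ$ and $L_{k,w}^\circ$ has at most $2a^3$ elements.
  By~\ref{itCodeg}, the term $k$ is thus local to at most $2a^3+a^2\cdot2a^3\cdot t\le3a^5t$ nodes.

  For the second statement, we show that at most $2a^3tr_w$ edges at a node $w\in L$ fail to be good.
  This suffices because $\sum_{w\in L}r_w\le a^2r$.
  If $a^3r_w>\Delta$, then $w$ has fewer than $a^3r_w$ edges in total.
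  Otherwise $|J(w)|\le\Delta$, and by~\ref{itOrient} we can orient the edges between $J(w)$ and $N(N(w))$ with out-degrees at most $t$.
  Every node of $H(w)$ is then the head of more than $t$ arcs, while at most $t|J(w)|$ arcs leave $J(w)$.
  Hence $|H(w)|\le|J(w)|$.
  By~\ref{itCodeg}, the number of nodes $v\in N(w)$ with a neighbor in $C(w)\cup H(w)$ is at most $t(|C(w)|+|H(w)|)\le2a^3tr_w$.
\end{proof}

Let $v\in R$ and $w\in U\subseteq N(v)$.
We say that a set $S\subseteq L$ \emph{isolates} $w$ in $(U,v)$ if
\begin{itemize}
  \item $S\cap N(v)=\{w\}$, and
  \item every term $k$ that is active at $S$ and satisfies $uv\in E_k$ for some $u\in U$ is local to $v$.
\end{itemize}
The construction of such sets is the core of the proof.
By~\eqref{eqActive}, a term becomes inactive if we put a node of $L_k$ into $S$ or keep a node of $R_k$ out of $N(S)$.
These two aims compete with each other, and an orientation will allow us to achieve both.

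\begin{lemma}
  \label{lemIsolation}
  Let $wv$ be a good edge, and let $U$ contain each node of $N(v)$ independently with probability $\theta$.
  Then, with probability at least $\theta/2$, we have $w\in U$ and some set isolates $w$ in $(U,v)$.
\end{lemma}

\begin{proof}
  Since $|C(w)|\le\Delta$, condition~\ref{itOrient} provides an orientation, with out-degrees at most $t$, of all edges that have an endnode in $C(w)$.
  Let $O(x)$ denote the set of out-neighbors of a node $x$, which is empty if $x$ is incident with none of these edges.
  For every $x\in C(w)\cup R$, we draw a bit $\xi_x$ that equals $1$ with probability $\theta$.
  These bits are independent of each other and of $U$.

  A node $j\in R$ is \emph{released} if $j\in J(w)$ and $j$ has a neighbor in $U\setminus\{w\}$.
  It is \emph{protected} if $\xi_j=1$ and it is not released.
  We put
  \[
    S:=\{w\}\cup\{z\in C(w) : \xi_z=1 \text{ and no node of } O(z) \text{ is protected}\}.
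  \]
  As $wv$ is good, $v$ has no neighbor in $C(w)$, and so $S\cap N(v)=\{w\}$.

  We will use the following observation twice.
  Consider at least $s$ events, each of probability at least $\theta/2$ and each determined by some of our independent random choices.
  Suppose that each event shares a choice with fewer than $h$ of the others.
  Then we can greedily select at least $s/h$ events that depend on pairwise disjoint sets of choices, and therefore
  \begin{equation}
    \label{eqNone}
    \Pr(\text{none of the events occurs})\le\exp\left(-\frac{\theta s}{2h}\right).
  \end{equation}

  \medskip\noindent
  \emph{Claim 1.
  Let $B\in\cL(w)$.
  With probability at least $1-n^{-8}$, the bundle $B$ meets $S$ or has a center that is not released.}

  \smallskip
  For $z\in B$, let $\cE_z$ be the event that $\xi_z=1$ and that $\xi_j=0$ for all $j\in O(z)$ other than the center of $B$.
  Its probability is at least $\theta(1-\theta)^t\ge\theta/2$.
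  If $\cE_z$ occurs, and $B$ has no center or a released center, then $z\in S$.
  Every node other than the center has at most $t$ neighbors in $B$.
  Hence $\cE_z$ shares a choice with at most $t(t-1)<t^2$ of the other events.
  By~\eqref{eqNone}, the probability that none of them occurs is at most $\exp(-\theta a/(2t^2))=e^{-25t}\le n^{-8}$.
  This proves Claim~1.

  \medskip\noindent
  \emph{Claim 2.
  Let $B\subseteq R$ be a bundle that has no center or has its center in $N(v)\setminus\{w\}$.
  With probability at least $1-n^{-8}$, we have $B\not\subseteq N(S)$.}

  \smallskip
  Let $B':=B\setminus N(w)$.
  Since $w$ is not the center of $B$, we have $|B'|\ge a-t\ge192t^4$.
  Moreover, $v\notin B'$.
  For $j\in B'$, let $\cE_j$ be the event that
  \begin{itemize}
    \item $\xi_j=1$,
    \item $\xi_z=0$ for all $z\in O(j)$, and
    \item in case $j\in J(w)$, no common neighbor of $j$ and $v$ lies in $U$.
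  \end{itemize}
  By~\ref{itCodeg}, its probability is at least $\theta(1-\theta)^{2t}\ge\theta/2$.
  Suppose that $\cE_j$ occurs, so that $j$ is protected.
  A neighbor $z\in C(w)$ of $j$ satisfies $z\in O(j)$ or $j\in O(z)$, and in both cases $z\notin S$.
  Since $j$ is not adjacent to $w$ either, we obtain $j\notin N(S)$.

  It remains to bound the dependencies.
  A node $z\in O(j)$ lies in $C(w)$.
  It is therefore not adjacent to $v$ and not the center of $B$, so it has at most $t$ neighbors in $B$.
  Thus the bits $\xi_z$ link $\cE_j$ to at most $t(t-1)$ other events.
  A common neighbor $u$ of $j$ and $v$ lies in $N(N(w))\setminus\{w\}$, and $u\notin H(w)$ because $wv$ is good.
  So $u$ has at most $2t$ neighbors in $J(w)$.
  Only events $\cE_{j'}$ with $j'\in J(w)$ depend on $U$, and hence the choices that define $U$ link $\cE_j$ to at most $t(2t-1)$ other events.
  Altogether, these are fewer than $3t^2$.
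  By~\eqref{eqNone}, the probability that no event $\cE_j$ occurs is at most $\exp(-192t^4\theta/(6t^2))=e^{-8t}\le n^{-8}$.
  This proves Claim~2.

  \medskip
  We apply Claim~1 to all bundles in $\cL(w)$, and Claim~2 to all bundles in the families $\cB(R_k)$ that satisfy its hypothesis.
  If there is any bundle at all, then $a\le n$, so we consider at most $2a^2r\le2n^4$ bundles.
  Consequently, all conclusions hold simultaneously with probability at least $1-2n^{-4}\ge1/2$.
  Neither $S$ nor the set of released nodes depends on whether $w\in U$.
  Hence, with probability at least $\theta/2$, all conclusions hold and $w\in U$.
  We show that $S$ then isolates $w$ in $(U,v)$.

  Suppose that $k$ is active at $S$, that $uv\in E_k$ with $u\in U$, and that $k$ is not local to $v$.
  Then $v\in R_k\setminus R_k^\circ$.
  By Lemma~\ref{lemBundles}, some bundle $B\in\cB(R_k)$ has no center or has a center in $N(v)$.
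  By~\eqref{eqActive} we have $B\subseteq N(S)$, so Claim~2 forces $B$ to have center $w$.
  Thus $w\in W_k$.

  Since $w\in S$ and $u\in L_k$, we get $u\ne w$ from~\eqref{eqActive}, and hence $u\in L_{k,w}$.
  Furthermore, $u\notin L_{k,w}^\circ$, as otherwise $k$ would be local to the common neighbor $v$ of $u$ and $w$.
  By Lemma~\ref{lemBundles}, some bundle $\tilde B\in\cB(L_{k,w})\subseteq\cL(w)$ has no center or has a center adjacent to $u$.
  Such a center belongs to $J(w)$ and is released, because $u\in U\setminus\{w\}$.
  In either case, Claim~1 shows that $\tilde B$ meets $S$.
  As $\tilde B\subseteq L_k$, this contradicts~\eqref{eqActive}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmMain}]
  If $m<16tn$, then~\eqref{eqTrivial} gives $\xc(K(G))\ge n>m/(16t)$.
  So assume that $m\ge16tn$.
  By~\eqref{eqReduction}, it suffices to show that $r=\Omega(m/t^{22})$.

  For $v\in R$, let $\gamma_v$ be the number of good edges at $v$, and let $\rho_v$ be the number of terms that are local to $v$.
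  By Lemma~\ref{lemIsolation} and linearity of expectation, there are sets $U'\subseteq U\subseteq N(v)$ with $|U'|\ge\theta\gamma_v/2$ such that each $w\in U'$ is isolated in $(U,v)$ by some set $S_w$.
  For all $u,w\in U'$, equations~\eqref{eqMatrix} and~\eqref{eqFactorization} give
  \[
    1-[u=w]=M_{uv,S_w}=\sum_{k \text{ local to } v}\lambda_k(uv)\,g_k(S_w).
  \]
  Viewed as a matrix indexed by $U'\times U'$, the left-hand side has rank at least $|U'|-1$, and the right-hand side has rank at most $\rho_v$.
  Hence $\rho_v\ge\gamma_v/(8t)-1$.
  Summing over $v\in R$ and using Lemma~\ref{lemCounting}, we obtain
  \[
    3a^5tr\ge\sum_{v\in R}\rho_v\ge\frac{m-2a^5tr}{8t}-n\ge\frac{m}{16t}-\frac{a^5r}{4}.
  \]
  It follows that $r\ge m/(64a^5t^2)=m/(64\cdot200^5\,t^{22})$.
\end{proof}

Together with Lemma~\ref{lemSparse} and~\eqref{eqTrivial}, the theorem determines the extension complexity for two classes of graphs up to a polylogarithmic factor.

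\begin{corollary}
  \label{corClasses}
  The bounds
  \[
    \Omega\left(n+\frac{m}{(\ln n)^{22}}\right)\le\xc(\STAB(G))\le m+2n
  \]
  hold for every bipartite graph of girth at least eight.
  They also hold with probability $1-o(1)$ for the random bipartite graph with sides of size $n/2$ and edge probability $p\le\sqrt{2/n}$.
\end{corollary}

For every prime power $q$, the incidence graph of a generalized quadrangle of order $q$ is bipartite and $(q+1)$-regular, has girth eight, and has $2(q^3+q^2+q+1)$ nodes~\cite{Benson66}.
These are the explicit graphs with $\xc(\STAB(G))=n^{4/3-o(1)}$ mentioned in the introduction.

\begin{proof}[Proof of Theorem~\ref{thmIntro}]
  For $p=\sqrt{2/n}$, the random graph of Lemma~\ref{lemSparse} has $(1+o(1))(n/2)^{3/2}>n^{3/2}/4$ edges and is $\lceil\ln n\rceil$-sparse with probability $1-o(1)$.
  Take such a graph and delete edges until $m$ remain.
  The resulting graph is still $\lceil\ln n\rceil$-sparse, so Theorem~\ref{thmMain} and~\eqref{eqTrivial} apply.
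\end{proof}

We close with two further classes of polytopes.
The \emph{order polytope} of a poset consists of all order-preserving maps from the poset to $[0,1]$, see~\cite{Stanley86}.
The \emph{perfectly matchable subgraph polytope} $\PMS(G)$ is the convex hull of all vectors $\chi^W$ such that $G[W]$ has a perfect matching.
For bipartite graphs, Balas \& Pulleyblank~\cite{BalasP83} described it as a projection of a polytope with $O(n+m)$ facets.

\begin{corollary}
  For all sufficiently large even $n$, there are a poset on $n$ elements and a bipartite graph $G$ with $n$ nodes and $\Theta(n^{3/2})$ edges such that the order polytope of the poset, $Q(G)$ and $\PMS(G)$ all have extension complexity $\Omega(n^{3/2}/(\ln n)^{22})$.
\end{corollary}

\begin{proof}
  Take the graph from the proof of Theorem~\ref{thmIntro} with $m=\lfloor n^{3/2}/4\rfloor$, and order $V$ by $u<v$ for $uv\in E$.
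  Replacing $x_v$ by $1-x_v$ for all $v\in R$ maps $\STAB(G)$ onto the order polytope of this poset.
  The bound for $Q(G)$ follows from Theorem~\ref{thmMain} and~\eqref{eqReduction}.
  Finally, the radial cone of $\PMS(G)$ at the origin is generated by the characteristic vectors of the edges, and its intersection with the hyperplane $y(L)=1$ is $Q(G)$.
  Proposition~\ref{propBasics} therefore gives $\xc(Q(G))\le\xc(\PMS(G))+1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aprile22}
M.~Aprile.
Extended formulations for matroid polytopes through randomized protocols.
\emph{Operations Research Letters} 50, 2022. arXiv:2106.12453.

\bibitem{AFFHM17}
M.~Aprile, Y.~Faenza, S.~Fiorini, T.~Huynh, and M.~Macchia.
Extension complexity of stable set polytopes of bipartite graphs.
In \emph{Graph-Theoretic Concepts in Computer Science (WG)}, 2017.

\bibitem{BalasP83}
E.~Balas and W.~Pulleyblank.
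The perfectly matchable subgraph polytope of a bipartite graph.
\emph{Networks} 13, 1983.

\bibitem{BeameP96}
P.~Beame and T.~Pitassi.
Simplified and improved resolution lower bounds.
In \emph{Foundations of Computer Science (FOCS)}, 1996.

\bibitem{Benson66}
C.~T. Benson.
Minimal regular graphs of girths eight and twelve.
\emph{Canadian Journal of Mathematics} 18, 1966.

\bibitem{CKWW15}
M.~Conforti, V.~Kaibel, M.~Walter, and S.~Weltge.
Subgraph polytopes and independence polytopes of count matroids.
\emph{Operations Research Letters} 43, 2015.

\bibitem{FMPTW15}
S.~Fiorini, S.~Massar, S.~Pokutta, H.~R. Tiwary, and R.~de~Wolf.
Exponential lower bounds for polytopes in combinatorial optimization.
\emph{Journal of the ACM} 62, 2015.

\bibitem{FredmanK84}
M.~L. Fredman and J.~Koml\'os.
On the size of separating systems and families of perfect hash functions.
\emph{SIAM Journal on Algebraic and Discrete Methods} 5, 1984.

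\bibitem{Fulkerson72}
D.~R. Fulkerson.
Anti-blocking polyhedra.
\emph{Journal of Combinatorial Theory, Series B} 12, 1972.

\bibitem{Hakimi65}
S.~L. Hakimi.
On the degrees of the vertices of a directed graph.
\emph{Journal of the Franklin Institute} 279, 1965.

\bibitem{HuL19}
H.~Hu and M.~Laurent.
On the linear extension complexity of stable set polytopes for perfect graphs.
\emph{European Journal of Combinatorics} 80, 2019.

\bibitem{Martin91}
R.~K. Martin.
Using separation algorithms to generate mixed integer model reformulations.
\emph{Operations Research Letters} 10, 1991.

\bibitem{NearCubic26}
\emph{A near-cubic lower bound on the extension complexity of the spanning tree polytope}.
Preprint, arXiv:2612.14834, 2026.

\bibitem{Rothvoss13}
T.~Rothvo\ss.
Some 0/1 polytopes need exponential size extended formulations.
\emph{Mathematical Programming} 142, 2013.

\bibitem{Rothvoss17}
T.~Rothvo\ss.
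The matching polytope has exponential extension complexity.
\emph{Journal of the ACM} 64, 2017.

\bibitem{Schrijver86}
A.~Schrijver.
\emph{Theory of Linear and Integer Programming}.
Wiley, 1986.

\bibitem{Stanley86}
R.~P. Stanley.
Two poset polytopes.
\emph{Discrete \& Computational Geometry} 1, 1986.

\bibitem{WalterW19}
M.~Walter and S.~Weltge.
Extended formulations for radial cones.
arXiv preprint, May 2018.

\bibitem{Yannakakis91}
M.~Yannakakis.
Expressing combinatorial optimization problems by linear programs.
\emph{Journal of Computer and System Sciences} 43, 1991.

\end{thebibliography}

\appendix

\section{Upper bound for dense graphs}

The conclusion of Corollary~\ref{corClasses} fails for dense random graphs.
The reason is that each of their stable sets is small on one of the two sides.
We exploit this by means of perfect hash families~\cite{FredmanK84}.

\begin{lemma}
  \label{lemUpper}
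  Let $s\ge1$ be an integer such that every stable set of $G$ has at most $s$ nodes in $L$ or at most $s$ nodes in $R$.
  Then $\xc(\STAB(G))=O(ns^3\log n)$.
\end{lemma}

\begin{proof}
  A uniformly random map $V\to\{1,\dots,s^2\}$ is injective on a given set of at most $s$ nodes with probability at least $1/2$.
  There are at most $(n+1)^s$ such sets.
  Hence there is a family of $O(s\log n)$ maps such that each of these sets is mapped injectively by some member.

  We factorize the slack matrix of~\eqref{eqStab}.
  The bounds on the variables contribute at most $2n$ to its nonnegative rank, so we only consider the edge inequalities.
  To every stable set $I$ we assign a side in which it has at most $s$ nodes, and a map $h$ from our family that is injective on these nodes.
  This splits the stable sets into $O(s\log n)$ classes.
  Fix one class, say with side $L$ and map $h$.
  We claim that every edge $uv$ and every stable set $I$ of this class satisfy
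  \begin{align*}
    1-|I\cap\{u,v\}|
    ={}&\sum_{j\in R}\ \sum_{i=1}^{s^2}\,[\,v=j,\ h(u)=i\,]\cdot[\,j\notin I,\ i\notin h(I\cap N(j))\,]\\
    &+\sum_{w\in L}\,[\,u\ne w,\ h(u)=h(w),\ v\in N(w)\,]\cdot[\,w\in I\,].
  \end{align*}
  Suppose first that no node $w\in I\cap N(v)$ has $h(w)=h(u)$.
  Then $u\notin I$, the second sum vanishes, and both sides equal $[v\notin I]$.
  Otherwise there is exactly one such node $w$.
  In this case $v\notin I$, the first sum vanishes, and both sides equal $[u\ne w]$.
  This proves the claim.

  Each summand is a nonnegative function of the edge times a nonnegative function of the stable set.
  So every class contributes at most $n(s^2+1)$ to the nonnegative rank, and Proposition~\ref{propBasics}~\ref{itSlack} completes the proof.
\end{proof}

\begin{corollary}
  Let $G$ be the random bipartite graph with sides of size $n/2$ and edge probability $p>0$.
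  Then $\xc(\STAB(G))=O(np^{-3}\log^4n)$ with probability $1-o(1)$.
\end{corollary}

\begin{proof}
  Let $s:=\lceil2\ln(n)/p\rceil$.
  The probability that some stable set has $s$ nodes on both sides is at most $(n/2)^{2s}e^{-ps^2}\le4^{-s}=o(1)$.
  If there is no such set, then Lemma~\ref{lemUpper} applies.
\end{proof}

\end{document}
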